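\documentclass[review]{elsarticle}

\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\ov}{\overline}

\begin{document}

\begin{frontmatter}

\title{Reduction numbers and the Eisenbud--Goto bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

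\begin{abstract}
Let $A$ be the homogeneous coordinate ring of a nondegenerate projective variety $X$ of degree $e$ and codimension $c$ over an algebraically closed field. The Eisenbud--Goto conjecture $\reg A \leqslant e-c$ is known to be false. We prove that three of its consequences are true. First, if the characteristic is zero or at least $e-c$, then every reduction number of $A$ is at most $e-c$. Equivalently, $A$ is generated in degrees at most $e-c$ over each of its linear Noether normalizations. Next, in every characteristic, the forms of degree $e-c+1$ vanishing on $X$ cut out $X$ as a set, and cut it out as a scheme along its smooth locus. Finally, a line not contained in $X$ meets $X$ in length at most $e-c+1$, and under the above condition on the characteristic every finite linear section of $X$ is $(e-c+1)$-regular. The singularities of $X$ are arbitrary, and $X$ may be reducible if it is connected in codimension one. The bounds are sharp.
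\end{abstract}

\begin{keyword}
Reduction number; Eisenbud--Goto conjecture; Noether normalization; Big Cohen--Macaulay modules; Defining equations; Secant lines
\MSC[2020] Primary 13A30, 13D02, 14N05; Secondary 13A35, 13C14, 13H15
\end{keyword}

\end{frontmatter}

\section{Introduction}

This paper answers three questions in which the expected bound is the difference between the degree and the codimension. We take them up in turn.

\textbf{I:}
Let $k$ be an algebraically closed field, $P$ a standard graded polynomial ring over $k$, and $\fa$ a homogeneous ideal of height $c \geqslant 1$. Set $A := P/\fa$ and $\fm := A_+$. Let $d \geqslant 1$ be the dimension of $A$, and $e$ its multiplicity. By a \emph{minimal reduction} of $\fm$ we mean an ideal $J = (T_1,\ldots,T_d)$ generated by a system of parameters consisting of linear forms. The corresponding \emph{reduction number} is
\[
r_J(A) := \min\{ n : \fm^{n+1} = J\fm^n \} = \max\{ n : (A/J)_n \neq 0 \}.
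\]
It is the largest degree of a minimal generator of $A$ as a module over $k[T_1,\ldots,T_d]$.

How large can $r_J(A)$ be in terms of $e$ and $c$? We make the following assumptions.

(I.1) The ideal $\fa$ contains no non-zero linear form. This can always be arranged by shrinking $P$.

(I.2) The ring $A$ is reduced and equidimensional.

(I.3) The ring $A$ is connected in codimension one. That is, if two minimal primes $\fp, \fp'$ are joined by an edge whenever $\dim A/(\fp+\fp') = d-1$, then the resulting graph is connected.

\begin{remark}
Every standard graded domain over $k$ satisfies (I.2) and (I.3). Nothing is assumed about the depth or the singularities of $A$. Without reducedness, or without connectedness, our bound fails; see Example~\ref{ex-needed}.
\end{remark}

One always has $r_J(A) \leqslant \reg A$; see \cite{Tr}. Eisenbud and Goto \cite{EG} conjectured that $\reg A \leqslant e-c$ when $A$ is a domain. Their conjecture therefore predicts
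\begin{equation}\label{eq-question}
r_J(A) \leqslant e-c.
\end{equation}
The conjecture is true for Cohen--Macaulay domains \cite{EG}, for Buchsbaum domains \cite{SV}, for integral curves \cite{GLP}, for connected reduced curves \cite{Gi}, and for smooth surfaces in characteristic zero \cite{Pi,La87}. So \eqref{eq-question} holds in these cases. Hoa and St\"uckrad \cite{HS} proved \eqref{eq-question} for simplicial toric rings and their monomial reductions. For an arbitrary domain of characteristic zero, Vasconcelos \cite{Va96} proved $r_J(A) \leqslant e-1$, a bound which does not involve the codimension.

McCullough and Peeva \cite{MP} disproved the Eisenbud--Goto conjecture, and showed that the regularity of a domain is not bounded by any polynomial in $e$. So \eqref{eq-question} cannot be obtained from the regularity in general, and to our knowledge it has remained open. Our main result is

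\begin{theorem}[= \ref{thm-main}]\label{first}
Assume {\rm (I.1), (I.2)} and {\rm (I.3)}. If $\ch k = 0$ or $\ch k \geqslant e-c$, then $r_J(A) \leqslant e-c$ for every minimal reduction $J$ of $\fm$.
\end{theorem}

To see what this says, resolve $A$ minimally over $k[T_1,\ldots,T_d]$. The regularity of $A$ can be read from this resolution. Theorem~\ref{first} shows that its zeroth term always obeys the Eisenbud--Goto bound, so every counterexample owes its existence to the later terms. The bound is attained for all $1 \leqslant c < e$ and $d \geqslant 2$; see Example~\ref{ex-sharp}.

We do not know whether \eqref{eq-question} holds when $0 < \ch k < e-c$. In that range we prove the following weaker statement, which is enough for the results of part II.

\begin{theorem}[= \ref{thm-power}]\label{first-power}
Assume {\rm (I.1), (I.2)} and {\rm (I.3)}, with $k$ of any characteristic. Then $y^{e-c-1}\fm^2 \subseteq J$ for every $y \in A_1$ and every minimal reduction $J$ of $\fm$.
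\end{theorem}

\textbf{II:}
Set $X := \operatorname{Proj} A$. The Eisenbud--Goto conjecture also predicts that $\fa$ is generated in degrees at most $e-c+1$, and this too is false \cite{MP}. One can still ask whether the forms of this degree cut out $X$. Mumford \cite{Mu} showed that the forms of degree $e$ cut out a variety as a set, and as a scheme if the variety is smooth. Noma \cite{No10} studied the question in degree $e-c+1$. In characteristic zero he answered it away from the singular locus and the points from which $X$ is projected non-birationally. For smooth $X$ he later proved that $\mathcal{I}_X(e-c+1)$ is semiample \cite{No18}. Our second result removes the exceptional centers of projection and the restriction on the characteristic.

\begin{theorem}[= \ref{thm-equations}]\label{second}
Assume {\rm (I.1), (I.2)} and {\rm (I.3)}, with $k$ of any characteristic. Let $\fb$ be the ideal generated by $\fa_{e-c+1}$. Then $\sqrt{\fb} = \fa$, and the support of $\fa/\fb$ is contained in the singular locus of $A$. In particular, if $X$ is smooth, then $\mathcal{I}_X(e-c+1)$ is globally generated.
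\end{theorem}

The singular locus cannot be left out of this statement; see Remark~\ref{rmk-MP}.

\textbf{III:}
A third consequence of the conjecture is that a line not contained in $X$ meets $X$ in length at most $e-c+1$. This is known for smooth varieties and in various singular cases; see \cite{Be,Kw,No10} and the references there. The question for arbitrary varieties is posed in \cite{No10}. Our last result is

\begin{theorem}[= \ref{cor-sections}]\label{third}
Assume {\rm (I.1), (I.2)} and {\rm (I.3)}.
\begin{enumerate}[{\rm (i)}]
\item A line not contained in $X$ meets $X$ in a scheme of length at most $e-c+1$.
\item If $\ch k = 0$ or $\ch k \geqslant e-c$, then every non-empty finite linear section of $X$ is $(e-c+1)$-regular.
\end{enumerate}
\end{theorem}

\emph{Methods of proof:}
Our argument resembles a strategy of Ghosh, Mallick and Puthenpurakal \cite{GMP}, which builds on \cite{Pu}. They place the extended Rees module of $M$ inside $M[t,t^{-1}]$, a large module without low local cohomology, and study the quotient $L^I(M)$, which is not finitely generated. A single graded component, $H^1(L^I(M))_{-1}$, then decides the depth question they consider, and for the ring itself it vanishes when $I$ is normal.

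We work over $B = k[T_1,\ldots,T_d]$. Let $W$ be the $B$-submodule of $A$ generated by $A_0$ and $A_1$. We place $A$ inside a large free $B$-module $G$ and study $L := G/W$. Again a single graded component, $\Tor^B_1(k,L)_1$, decides the depth of $L$. We make it vanish by building $G$ from the big Cohen--Macaulay algebras of Hochster and Huneke \cite{HH}. No theorem of \cite{GMP} is needed for this. The outcome is

\begin{theorem}[= \ref{cor-split}]\label{split}
Assume {\rm (I.1), (I.2)} and {\rm (I.3)}, and let $\ch k > 0$. Then $W$ is free of rank $c+1$, and $A = W \oplus S$ for a graded torsion-free $B$-module $S$ of rank $e-c-1$.
\end{theorem}

Multiplication by a linear form, followed by the projection onto $S$, is an endomorphism of $S$. The Cayley--Hamilton theorem for this endomorphism gives equations of the required degree. Characteristic zero follows by reduction modulo $p$.

\begin{remark}
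The use of the Cayley--Hamilton theorem and of polarization to bound reduction numbers is due to Vasconcelos \cite{Va96}, who applies them to $A$ itself. We save $c-1$ degrees by applying them to $S$, which is not an $A$-module. The module $S \cong A/W$ is a graded counterpart of the Sally module of \cite{Va94}, and our bound $\operatorname{rank} S + 1$ has the same form as Rossi's bound \cite{Ro} for primary ideals in dimension at most two. For smooth complex varieties, Theorem~\ref{split} is closely related to Lazarsfeld's theorem \cite{La80} on the positivity of the bundle attached to a branched covering of projective space.
\end{remark}

The paper is arranged as follows. Section~\ref{sec2} collects the facts on free modules and integral extensions that are used later. In Section~\ref{sec3} we construct $G$ and prove Theorem~\ref{split}. Section~\ref{sec4} contains the proofs of Theorems~\ref{first} and \ref{first-power}, and Section~\ref{sec5} those of Theorems~\ref{second} and \ref{third}.

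\section{Preliminaries on free modules and integral extensions}\label{sec2}

The notation $k, P, \fa, A, \fm, d, c, e$ and $X$ of the introduction is kept throughout. Maps of graded modules have degree zero unless we say otherwise.

\begin{hypothesis}\label{hyp}
The ring $A$ satisfies (I.1), (I.2) and (I.3), and $J = (T_1,\ldots,T_d)$ is a minimal reduction of $\fm$. We complete the $T_i$ to a basis $T_1,\ldots,T_d,Y_1,\ldots,Y_c$ of $P_1 = A_1$, and write $y_i$ for $Y_i$ viewed in $A$. We set
\[
B := k[T_1,\ldots,T_d], \qquad W := B + By_1 + \cdots + By_c \subseteq A, \qquad s := e-c-1.
\]
\end{hypothesis}

\begin{para}\label{par-rank}
The ring $A$ is a finite $B$-module of rank $e$. By (I.2), the $T_i$ form a system of parameters modulo each minimal prime of $A$. Hence a non-zero element of $B$ lies in no minimal prime. As $A$ is reduced, it is a torsion-free $B$-module. Note also that
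\begin{equation}\label{eq-W}
W_n = A_n \ \text{ for } n \leqslant 1, \qquad W_n \subseteq B_+W \subseteq J \ \text{ for } n \geqslant 2.
\end{equation}
\end{para}

The next two lemmas are standard.

\begin{lemma}\label{lem-free}
Let $G$ be a graded $B$-module, not necessarily finitely generated, with $G_n = 0$ for $n<0$ and $\Tor^B_1(k,G) = 0$. Then any family of homogeneous elements whose images form a $k$-basis of $G/B_+G$ is a $B$-basis of $G$.
\end{lemma}

\begin{proof}
Nakayama's lemma holds for graded modules that vanish in all sufficiently low degrees. So the family defines a surjection $F \to G$ with $F$ free and $F/B_+F \cong G/B_+G$. Its kernel $N$ satisfies $N/B_+N \cong \Tor^B_1(k,G) = 0$, and hence $N=0$.
\end{proof}

\begin{lemma}\label{lem-CH}
Let $S$ be a finitely generated graded torsion-free $B$-module of rank $s$, and let $\delta \colon S \to S$ be $B$-linear of degree one. Let $K$ be the fraction field of $B$, and let
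\[
\chi(u) = u^s + b_1u^{s-1} + \cdots + b_s
\]
be the characteristic polynomial of $\delta$ on $S \otimes_B K$. Then $b_j \in B_j$ for all $j$, and $\chi(\delta) = 0$ on $S$.
\end{lemma}

\begin{proof}
For every prime $\fp$ of height one in $B$, the module $S_\fp$ is free, so $b_j \in B_\fp$. Since $B$ is normal, $b_j \in B$. Choose a $K$-basis $v_1,\ldots,v_s$ consisting of homogeneous elements of $S$. The $(i,l)$ entry of the matrix of $\delta$ is a homogeneous fraction of degree $\deg v_l - \deg v_i + 1$. So the principal $j \times j$ minors, and with them $b_j$, are homogeneous of degree $j$. The last assertion is the Cayley--Hamilton theorem, because $S \subseteq S \otimes_B K$.
\end{proof}

\begin{para}[\bf Graded absolute integral closures]\label{par-plus}
Let $R$ be a standard graded domain over $k$. If $R=k$, set $R^+ := k$. Otherwise choose $0 \neq x \in R_1$. Inverting the non-zero homogeneous elements of $R$ gives a ring $K_0[x,x^{-1}]$, where $K_0$ is a field. Let $\Omega$ be an algebraic closure of $K_0$, and let $R^+$ be the integral closure of $R$ in $\Omega[x]$. This is the ring called $R^{+\mathrm{gr}}$ in \cite{HH}. It is an $\mathbb{N}$-graded domain. Its elements of degree zero are algebraic over $k$, so
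\[
(R^+)_0 = k.
\]
Every $\mathbb{N}$-graded domain $R' \supseteq R$ that is integral over $R$ embeds in $R^+$ as a graded $R$-algebra. This is clear if $R=k$, and otherwise $R' \subseteq K_0'[x]$ for an algebraic extension $K_0'$ of $K_0$.

It follows that for each homogeneous prime $\fq$ of $R$ there is a homomorphism of graded $R$-algebras
\[
R^+ \longrightarrow (R/\fq)^+.
\]
Indeed, choose a prime of $R^+$ lying over $\fq$. Its homogeneous elements generate a homogeneous prime $Q$ lying over $\fq$, and $R^+/Q$ embeds in $(R/\fq)^+$.
\end{para}

We use the following two published results.

\begin{theorem}[Hochster--Huneke {\cite[Theorem~5.15]{HH}}]\label{thm-HH}
If $\ch k > 0$, then every homogeneous system of parameters of $R$ is a regular sequence on $R^+$.
\end{theorem}

\begin{theorem}[Hochster {\cite{Ho}}]\label{thm-Ho}
Let $R$ be a regular Noetherian domain of prime characteristic, and $R \subseteq R'$ an integral extension. Then $IR' \cap R = I$ for every ideal $I$ of $R$.
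\end{theorem}

\begin{lemma}\label{lem-tor}
Assume Hypothesis~{\rm\ref{hyp}} and $\ch k > 0$. If $\fq$ is a homogeneous prime of $A$ with $\dim A/\fq = d-j$, then $\Tor_i^B(k,(A/\fq)^+) = 0$ for all $i>j$.
\end{lemma}

\begin{proof}
Set $H := (A/\fq)^+$. After a linear change of the $T_i$, we may assume that $T_1,\ldots,T_{d-j}$ is a system of parameters of $A/\fq$. By Theorem~\ref{thm-HH} it is a regular sequence on $H$. So the Koszul homology of $T_1,\ldots,T_d$ on $H$, which computes $\Tor^B(k,H)$, is the Koszul homology of the remaining $j$ elements on $H/(T_1,\ldots,T_{d-j})H$.
\end{proof}

\begin{para}[\bf Reduction to positive characteristic]\label{par-spread}
Suppose that $\ch k = 0$ and that Hypothesis~\ref{hyp} holds. We may also fix a smooth closed point $\xi \neq 0$ of $\operatorname{Spec} A$. Choose a finitely generated $\mathbb{Z}$-subalgebra $D$ of $k$ that contains $1/e!$ and over which $\fa$, its minimal primes, the $T_i$ and $\xi$ are defined. Write $A_D = P_D/\fa_D$ for the resulting model.

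By generic flatness and the constructibility theorems of \cite[\S 9]{EGA}, after inverting one element of $D$ the following holds. The ring $A_D$ is flat over $D$. Its geometric fibres are reduced. The models of the irreducible components of $\operatorname{Spec} A$ give the irreducible components of each geometric fibre, and these components and their pairwise intersections keep their dimensions. In each geometric fibre the $T_i$ are a system of parameters, and $\xi$ is a non-zero smooth point.

Let $\kappa$ be the algebraic closure of the residue field of a maximal ideal of $D$. Then $\ch \kappa > e$. By flatness, $A_\kappa := A_D \otimes_D \kappa$ has the same Hilbert function as $A$, and its defining ideal is $\fa_D \otimes_D \kappa$. So $A_\kappa$ satisfies Hypothesis~\ref{hyp} with the same $d$, $c$ and $e$. We will combine this with the fact that the rank over $k$ of a matrix with entries in $D$ is at least its rank over $\kappa$.
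\end{para}

\section{Depth of the quotient module $L$}\label{sec3}

In this section we assume Hypothesis~\ref{hyp} and $\ch k > 0$. We embed $A$ in a free $B$-module $G$ for which $G/W$ is again free. We first show that only one graded component can obstruct this.

\begin{lemma}\label{lem-crucial}
Let $G$ be a graded free $B$-module with $G_n=0$ for $n<0$, and suppose that $A$ is a graded $B$-submodule of $G$. Set $L := G/W$. Then $\Tor_1^B(k,L)_n = 0$ for $n \neq 1$, and
\[
\Tor^B_1(k,L)_1 \cong (A_1 \cap B_1G_0)/B_1 .
\]
If this component vanishes, then $L$ is free, and $1,y_1,\ldots,y_c$ is part of a homogeneous $B$-basis of $G$.
\end{lemma}

\begin{proof}
Since $G$ is free, the sequence $0 \to W \to G \to L \to 0$ gives
\[
\Tor_1^B(k,L) = \ker\left( W/B_+W \longrightarrow G/B_+G \right).
\]
By \eqref{eq-W} we have $W/B_+W = A_0 \oplus A_1/B_1$, with $k$-basis $1,y_1,\ldots,y_c$. Moreover $(B_+G)_0 = 0$ and $(B_+G)_1 = B_1G_0$. This proves the formulas. If the kernel is zero, then the images of $1,y_1,\ldots,y_c$ extend to a homogeneous basis of $G/B_+G$. Now apply Lemma~\ref{lem-free} to $L$ and to $G$.
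\end{proof}

So it suffices to find such a module $G$ with $G_0 = A_0$. If $A$ is a domain, $G = A^+$ will do. In general we glue the rings $(A/\fp)^+$ along a tree.

\begin{theorem}\label{thm-G}
There is a graded free $B$-module $G$, containing $A$ as a graded $B$-submodule, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item $G_n = 0$ for $n<0$, and $G_0 = A_0$.
\item If $\fn$ is a maximal ideal of $B$ such that $A_\fn := A \otimes_B B_\fn$ is regular, then $A/\fn A \to G/\fn G$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\fp_1,\ldots,\fp_m$ be the minimal primes of $A$, and set $R_i := A/\fp_i$. Choose a spanning tree of the graph in (I.3). For each edge $\gamma = \{i,j\}$ of the tree, with $i<j$, choose a homogeneous prime $\fq_\gamma \supseteq \fp_i+\fp_j$ with $\dim A/\fq_\gamma = d-1$. Set $H_\gamma := (A/\fq_\gamma)^+$. By \ref{par-plus} there are homomorphisms of graded $A$-algebras
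\[
\varphi_{\gamma,i} \colon R_i^+ \longrightarrow H_\gamma, \qquad \varphi_{\gamma,j} \colon R_j^+ \longrightarrow H_\gamma .
\]
Set $E := \bigoplus_i R_i^+$ and $H := \bigoplus_\gamma H_\gamma$. Define $\theta \colon E \to H$ by letting the $\gamma$-component of $\theta(g_1,\ldots,g_m)$ be $\varphi_{\gamma,i}(g_i) - \varphi_{\gamma,j}(g_j)$. In degree zero, $\theta$ is the incidence map $k^m \to k^{m-1}$ of a tree. This map is surjective, and its kernel is the diagonal copy of $k$.

Choose a graded free $B$-module $F$, with a basis in positive degrees, and a surjection $F \to \bigoplus_{n \geqslant 1} H_n$. Together with $\theta$, it gives an exact sequence of graded $B$-modules
\[
0 \longrightarrow G \longrightarrow E \oplus F \longrightarrow H \longrightarrow 0,
\]
which defines $G$. By Lemma~\ref{lem-tor}, $\Tor_1^B(k,E \oplus F) = 0$ and $\Tor_2^B(k,H)=0$. Hence $\Tor_1^B(k,G) = 0$, and $G$ is free by Lemma~\ref{lem-free}.

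The natural map $A \to E$ is injective because $A$ is reduced. Its image is killed by $\theta$, because the maps $\varphi_{\gamma,i}$ are $A$-algebra homomorphisms. So $a \mapsto (a,0)$ embeds $A$ in $G$. Since $F_0=0$, the space $G_0$ is the kernel of $\theta$ in degree zero, which is $A_0$. This proves (i).

Suppose that $A_\fn$ is regular. Then $A_\fn = \prod_i (R_i)_\fn$, and each $(R_i)_\fn$ is a regular domain. By Theorem~\ref{thm-Ho}, the maps $R_i/\fn R_i \to R_i^+/\fn R_i^+$ are injective. So $A/\fn A \to E/\fn E$ is injective. This map factors through $G/\fn G$, which proves (ii).
\end{proof}

By a \emph{retraction} we mean a graded $B$-linear map $\rho \colon A \to W$ that is the identity on $W$.

\begin{corollary}\label{cor-split}
The module $W$ is free with basis $1,y_1,\ldots,y_c$, and a retraction exists. For any retraction $\rho$, the module $S := \ker\rho$ is torsion-free of rank $s = e-c-1$, and $A = W \oplus S$. In particular, $s \geqslant 0$.
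\end{corollary}

\begin{proof}
Let $G$ be as in Theorem~\ref{thm-G}. Then $B_1G_0 = B_1$. By Lemma~\ref{lem-crucial}, $1,y_1,\ldots,y_c$ is part of a homogeneous basis of $G$. So $W$ is a free graded direct summand of $G$, and a projection $G \to W$ restricts to a retraction. The assertions on $S$ follow from \ref{par-rank}.
\end{proof}

In Section~\ref{sec5} we will need to prescribe the retraction on one fibre.

\begin{corollary}\label{cor-prescribe}
Let $\fn := (T_1-1,T_2,\ldots,T_d) \subseteq B$, and suppose that $A_\fn$ is regular. Write $\ov{N} := N/\fn N$ for a $B$-module $N$. Then every vector space complement of $\ov{W}$ in $\ov{A}$ equals $\ov{\ker\rho}$ for some retraction $\rho$.
\end{corollary}

\begin{proof}
Let $\sigma \colon \ov{A} \to \ov{W}$ be the projection along the given complement. By Theorem~\ref{thm-G}(ii), it extends to a $k$-linear map $\sigma \colon \ov{G} \to \ov{W}$. Choose a homogeneous basis of $G$ consisting of $1,y_1,\ldots,y_c$ and further elements $g_\lambda$. Since $G_0 = k$, each $g_\lambda$ has degree $n_\lambda \geqslant 1$. Write $\sigma(\ov{g_\lambda}) = a_{\lambda 0} + \sum_i a_{\lambda i}\ov{y_i}$ with $a_{\lambda i} \in k$. Define $\rho \colon G \to W$ to be the identity on $W$, with
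\[
\rho(g_\lambda) := a_{\lambda 0}T_1^{n_\lambda} + \sum_{i=1}^c a_{\lambda i}T_1^{n_\lambda-1}y_i .
\]
This is a graded map which reduces to $\sigma$ modulo $\fn$. Its restriction to $A$ is the required retraction.
\end{proof}

\section{On the reduction number $r_J(A)$}\label{sec4}

We assume Hypothesis~\ref{hyp}. Note that $s \geqslant 0$ in every characteristic, by Corollary~\ref{cor-split} and \ref{par-spread}.

\begin{para}\label{par-delta}
Let $\ch k > 0$. Fix a retraction $\rho$ with kernel $S$, and an element $y \in A_1$. Define
\[
\delta \colon S \longrightarrow S, \qquad \delta(v) := yv - \rho(yv).
\]
This map is $B$-linear of degree one. By Lemma~\ref{lem-CH}, its characteristic polynomial $\chi(u) = u^s + b_1u^{s-1} + \cdots + b_s$ satisfies
\begin{equation}\label{eq-CH}
b_j \in B_j \quad \text{and} \quad \chi(\delta) = 0.
\end{equation}
When $s=0$, we have $S=0$ and $\chi = 1$.
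\end{para}

The following lemma shows that, modulo $J$, the map $\delta$ is just multiplication by $y$.

\begin{lemma}\label{lem-power}
If $\ch k > 0$, then $y^sA_2 \subseteq J$ for every $y \in A_1$.
\end{lemma}

\begin{proof}
Use the notation of \ref{par-delta}. By \eqref{eq-W}, $S_n = 0$ for $n \leqslant 1$. So for every $v \in S$, the element $\rho(yv)$ lies in $\bigoplus_{n \geqslant 3} W_n$, which is contained in $J$. Hence $yv \equiv \delta(v) \pmod J$. By induction, $y^jv \equiv \delta^j(v) \pmod J$ for all $j \geqslant 0$. By \eqref{eq-CH},
\[
\delta^s(v) = -\left( b_1\delta^{s-1}(v) + \cdots + b_sv \right) \in B_+S \subseteq J.
\]
Therefore $y^sS \subseteq J$. Finally, $A_2 = W_2 \oplus S_2$, and $W_2 \subseteq J$ by \eqref{eq-W}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm-main}
If $\ch k = 0$ or $\ch k \geqslant e-c$, then $r_J(A) \leqslant e-c$.
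\end{theorem}

\begin{proof}
We must show that $A_{s+2} \subseteq J$. Suppose first that $\ch k \geqslant e-c = s+1$. Then $s!$ is a unit in $k$, so $A_s$ is spanned by $s$th powers of linear forms. By Lemma~\ref{lem-power}, $A_{s+2} = A_sA_2 \subseteq J$.

Now let $\ch k = 0$. The assertion says that the map
\[
\fa_{s+2} \oplus (P_{s+1})^{\oplus d} \longrightarrow P_{s+2}, \qquad (f,h_1,\ldots,h_d) \longmapsto f + \sum_i T_ih_i,
\]
is surjective. With $D$ and $\kappa$ as in \ref{par-spread}, this map is defined over $D$. It is surjective over $\kappa$ by the first case, so it is surjective over $k$.
\end{proof}

\begin{theorem}\label{thm-power}
In every characteristic, $y^{e-c-1}\fm^2 \subseteq J$ for all $y \in A_1$.
\end{theorem}

\begin{proof}
Use Lemma~\ref{lem-power} if $\ch k > 0$, and Theorem~\ref{thm-main} if $\ch k = 0$.
\end{proof}

Theorem~\ref{thm-main} applies to blow-up algebras through the fibre cone. For an ideal $I$ of a local ring $(R,\fn)$, set $F(I) := \bigoplus_{n \geqslant 0} I^n/\fn I^n$. Write $\mu(I)$ for the minimal number of generators of $I$, and $l(I)$ for its analytic spread.

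\begin{corollary}\label{cor-fibre}
Let $(R,\fn)$ be a Noetherian local ring whose residue field is algebraically closed of characteristic zero. Let $I$ be a proper ideal such that $F(I)$ is a domain of positive dimension. Then, for every minimal reduction $Q$ of $I$,
\[
r_Q(I) \leqslant e(F(I)) - \mu(I) + l(I).
\]
\end{corollary}

\begin{proof}
The ring $F(I)$ has codimension $\mu(I)-l(I)$. The ideal $Q$ induces a minimal reduction $J$ of $F(I)_+$, and $r_Q(I) = r_J(F(I))$ by Nakayama's lemma. If the codimension is zero, this number is zero. Otherwise apply Theorem~\ref{thm-main}.
\end{proof}

For instance, $F(I)$ is a domain whenever $I$ is generated by forms of one degree in a standard graded domain over $k$.

\begin{example}\label{ex-sharp}
Let $1 \leqslant c < e$. Let $A$ be the subring of $k[t,u]$ generated by the $c+2$ monomials
\[
t^{e-i}u^i, \qquad i \in \{0,1\} \cup \{e-c+1,\ldots,e\},
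\]
each given degree one. This is a domain of dimension $2$, codimension $c$ and multiplicity $e$. Take $J = (t^e,u^e)$ and $y = t^{e-1}u$. The exponent of $u$ in $y^{e-c}$ is $e-c$. This is less than $e$, and it is not a sum of $e-c-1$ of the listed exponents. So $y^{e-c} \notin J$, and $r_J(A) \geqslant e-c$. Adjoining variables gives examples for every $d \geqslant 2$.

The last $c$ coordinates define a line which meets the curve $X$ in length $e-c+1$. So the bounds in Theorems~\ref{second} and \ref{third} are sharp as well.
\end{example}

\begin{example}\label{ex-needed}
In $k[x_1,x_2,x_3,x_4]$, consider the ideals
\[
(x_1,x_2) \cap (x_3,x_4) \qquad \text{and} \qquad (x_1,x_2)^2 + (x_1x_3-x_2x_4).
\]
The first quotient ring is reduced and equidimensional but violates (I.3). The second has a single associated prime but is not reduced. In both cases $e=c=2$, while $r_J(A) \geqslant 1$ for every $J$.
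\end{example}

\section{Equations and linear sections of projective varieties}\label{sec5}

We assume (I.1), (I.2) and (I.3), and keep $s = e-c-1$. The minimal reduction $J$ will now be chosen to suit the point under consideration.

\subsection{Equations of degree $e-c+1$}

We first write the relation \eqref{eq-CH} as an element of $\fa$.

\begin{para}\label{par-equations}
Assume Hypothesis~\ref{hyp} and $\ch k>0$. Fix a retraction $\rho$ with kernel $S$. Let $Y$ be a $k$-linear combination of $Y_1,\ldots,Y_c$, let $y$ be its image in $A$, and let $\delta$ and $\chi$ be as in \ref{par-delta}. Since $W$ is free, there is a $B$-linear map $\iota \colon W \to P$ with $\iota(1) = 1$ and $\iota(y_i) = Y_i$.

Fix $w \in \{y_1,\ldots,y_c\}$. Starting from $v_{-1} := w$ and $f_{-1} := \iota(w)$, define for $j \geqslant -1$
\[
v_{j+1} := yv_j - \rho(yv_j) \in S, \qquad f_{j+1} := Yf_j - \iota(\rho(yv_j)) \in P.
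\]
By induction, $f_j$ is a form of degree $j+2$ whose image in $A$ is $v_j$. Also $v_j = \delta^j(v_0)$ for $j \geqslant 0$. Set
\[
g_w := f_s + b_1f_{s-1} + \cdots + b_sf_0 .
\]
The image of $g_w$ in $A$ is $\chi(\delta)(v_0) = 0$. So $g_w \in \fa_{s+2}$.
\end{para}

We will show that, for suitable choices, the $c$ forms $g_w$ generate $\fa$ at a given smooth point.

\begin{lemma}\label{lem-choice}
Let $\ch k>0$, and let $\xi \neq 0$ be a smooth closed point of $\operatorname{Spec} A$. One can choose $T_1,\ldots,T_d$, $Y$ and $\rho$ so that the following hold. Here $\fn = (T_1-1,T_2,\ldots,T_d)$, $u_0 := Y(\xi)$, and a bar denotes reduction modulo $\fn$.
\begin{enumerate}[{\rm (i)}]
\item The point $\xi$ lies over $\fn$, and $A_\fn$ is regular.
\item $\ov{A} = k \times A'$, where the first projection is evaluation at $\xi$, and $y-u_0$ is a unit in $A'$.
\item $\ov{S}$ has dimension $s$, the characteristic polynomial of $\ov\delta$ is $\ov\chi$, and $\ov\chi(u_0) \neq 0$.
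\end{enumerate}
\end{lemma}

\begin{proof}
Let $x \in X$ be the point determined by $\xi$. Let $T_2,\ldots,T_d$ be general linear forms vanishing at $x$, and set $Z := X \cap V(T_2,\ldots,T_d)$. The linear forms vanishing at $x$ have no other base point. We have $\dim X = d-1$, and the singular locus of $X$ has smaller dimension and does not contain $x$. So $Z$ is finite and lies in the smooth locus of $X$. The forms also cut $X$ transversally at $x$, so $Z$ is reduced at $x$.

Choose a linear form $T_1$ that vanishes at no point of $Z$ and has $T_1(\xi)=1$. Then $T_1,\ldots,T_d$ is a system of parameters, $\ov A$ is the coordinate ring of $Z$ in the chart $T_1 = 1$, and (i) holds. The points of $Z$ have the same $T$-coordinates in this chart, so they are distinguished by their $Y$-coordinates. Hence a general combination $Y$ of the $Y_i$ takes the value $u_0$ only at $\xi$. This gives (ii).

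Consider the linear map
\[
\ov A \longrightarrow \ov A/\ov W, \qquad a \longmapsto (y-u_0)a + \ov W,
\]
and let $C$ be its kernel. The map is surjective, because $(y-u_0)\ov A = 0 \times A'$ and $1 \in \ov W$. So $\dim C = \dim \ov W$. Two subspaces of equal dimension have a common complement. By Corollary~\ref{cor-prescribe}, we can therefore choose $\rho$ so that $\ov S \cap C = 0$.

The ring $A_\fn$ is regular, and it is finite and torsion-free over $B_\fn$. So it is free over $B_\fn$. Its summand $S_\fn$ is then free of rank $s$, which gives the first two assertions of (iii). If $v \in \ov S$ and $\ov\delta(v) = u_0v$, then $(y-u_0)v = \ov\rho(yv) \in \ov W$. So $v \in \ov S \cap C = 0$. Hence $\ov\chi(u_0) \neq 0$.
\end{proof}

\begin{lemma}\label{lem-jacobian}
With the choices of Lemma~{\rm\ref{lem-choice}}, the differentials of $g_{y_1},\ldots,g_{y_c}$ at $\xi$ are linearly independent.
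\end{lemma}

\begin{proof}
Let $\tau$ be a tangent vector of $\operatorname{Spec} P$ at $\xi$ which is killed by the differentials of $T_1,\ldots,T_d$ and of $g_{y_1},\ldots,g_{y_c}$. It suffices to prove that $\tau = 0$, since the tangent space has dimension $d+c$.

Set $k[\varepsilon] := k[z]/(z^2)$. We view $\tau$ as a $k$-algebra homomorphism $\phi \colon P \to k[\varepsilon]$ that reduces to evaluation at $\xi$ modulo $\varepsilon$. Our assumptions say that $\phi(\fn) = 0$ and that $\phi(g_w) = 0$ for $w = y_1,\ldots,y_c$. Set $\eta := \phi(Y)$. Then $\eta \equiv u_0 \pmod{\varepsilon}$, so $\ov\chi(\eta)$ is a unit of $k[\varepsilon]$.

The map $\phi\circ\iota$ induces a $k$-linear map $\ell \colon \ov W \to k[\varepsilon]$. We extend it to $\ov A = \ov W \oplus \ov S$ as follows. The endomorphism $\lambda \mapsto \eta\lambda - \lambda\circ\ov\delta$ of the free $k[\varepsilon]$-module $\operatorname{Hom}_k(\ov S,k[\varepsilon])$ has determinant $\ov\chi(\eta)$, so it is bijective. Hence there is a unique way to define $\ell$ on $\ov S$ so that $\eta\,\ell(v) - \ell(\ov\delta(v)) = \ell(\ov\rho(yv))$ for all $v \in \ov S$. This condition says that
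\begin{equation}\label{eq-linear}
\ell(yv) = \eta\,\ell(v) \qquad \text{for all } v \in \ov S.
\end{equation}

Fix $w \in \{y_1,\ldots,y_c\}$, and set $\Delta := \eta\,\ell(w) - \ell(yw)$. From now on we omit the bars over elements. We claim that
\[
\phi(f_j) = \ell(v_j) + \eta^j\Delta \qquad \text{for all } j \geqslant 0.
\]
For $j=0$ we have $\phi(f_0) = \eta\,\ell(w) - \ell(\rho(yw)) = \ell(v_0) + \Delta$. If the claim holds for $j$, then \eqref{eq-linear} gives
\[
\phi(f_{j+1}) = \eta\,\ell(v_j) + \eta^{j+1}\Delta - \ell(\rho(yv_j)) = \ell(v_{j+1}) + \eta^{j+1}\Delta .
\]
This proves the claim. It follows that
\[
0 = \phi(g_w) = \ell\big(\chi(\delta)(v_0)\big) + \ov\chi(\eta)\Delta = \ov\chi(\eta)\Delta .
\]
So $\Delta = 0$. Thus $\ell(ya) = \eta\,\ell(a)$ holds for $a = y_1,\ldots,y_c$. It holds for $a=1$ by the definition of $\eta$, and for $a \in \ov S$ by \eqref{eq-linear}. Hence it holds for all $a \in \ov A$.

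Since $(\eta-u_0)^2=0$, the map $\ell$ vanishes on $(y-u_0)^2\ov A = 0 \times A'$. As $\ell(1)=1$, we get $\ell(a) = a(\xi)$ for all $a \in \ov A$. In particular $\phi(Y_i) = \ell(y_i)$ lies in $k$ for every $i$. The same is true of each $\phi(T_i)$. Therefore $\tau=0$.
\end{proof}

\begin{theorem}\label{thm-equations}
Let $k$ have any characteristic, and let $\fb$ be the ideal of $P$ generated by $\fa_{e-c+1}$. Then $\sqrt{\fb} = \fa$, and the support of $\fa/\fb$ is contained in the singular locus of $A$.
\end{theorem}

\begin{proof}
Let $\xi$ be a closed point of $\operatorname{Spec} P$ outside $V(\fa)$. The linear forms vanishing at $\xi$ define a line that meets $V(\fa)$ only at the origin. So we can choose a system of parameters $T_1,\ldots,T_d$ of $A$ among them. Choose a linear form $Y$ with $Y(\xi) \neq 0$. By Theorem~\ref{thm-power}, there are forms $h_i$ such that
\[
Y^{s+2} - \sum_i T_ih_i \in \fa_{s+2}.
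\]
This form does not vanish at $\xi$. Hence $V(\fb) = V(\fa)$, and $\sqrt{\fb} = \fa$ because $\fa$ is radical.

Now let $\xi$ be a smooth closed point of $V(\fa)$. By (I.1) and $c \geqslant 1$, it is not the origin. We claim that the differentials at $\xi$ of the elements of $\fa_{s+2}$ span a space of dimension at least $c$. If $\ch k>0$, this is Lemma~\ref{lem-jacobian}. If $\ch k=0$, the claim is a lower bound for the rank of a matrix over the ring $D$ of \ref{par-spread}, and it holds because it holds over $\kappa$.

So $\fb$ contains $c$ elements that are part of a regular system of parameters of the local ring $P_\xi$. They generate a prime of height $c$ contained in $\fa P_\xi$, which is itself a prime of height $c$. Hence $\fb P_\xi = \fa P_\xi$.

Thus every closed point of the support of $\fa/\fb$ is a singular point of $A$. The support and the singular locus are both closed, so the theorem follows.
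\end{proof}

\begin{remark}\label{rmk-MP}
The second assertion does not extend to singular points. By \cite{MP}, there is a prime $\fa$ satisfying (I.1) with a minimal generator of degree greater than $e$. Adjoin a variable to $P$. The resulting projective cone has the same degree and codimension, and its ideal sheaf is not generated at the vertex by forms of degree $e-c+1$.
\end{remark}

\subsection{Linear sections}

Theorem~\ref{thm-main} has the following geometric form.

\begin{corollary}\label{cor-restriction}
Suppose that $\ch k=0$ or $\ch k \geqslant e-c$. Let $\Lambda$ be a linear subspace of $\operatorname{Proj} P$ disjoint from $X$. Then every form of degree $e-c+1$ on $\Lambda$ is the restriction of an element of $\fa$.
\end{corollary}

\begin{proof}
The linear forms in the ideal $I(\Lambda)$ have no common zero on $X$. So they include a system of parameters of $A$. By Theorem~\ref{thm-main}, $P/(\fa+I(\Lambda))$ vanishes in degree $e-c+1$.
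\end{proof}

\begin{corollary}\label{cor-sections}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item In every characteristic, a line not contained in $X$ meets $X$ in a scheme of length at most $e-c+1$.
\item Suppose that $\ch k=0$ or $\ch k \geqslant e-c$. Let $\Pi$ be a linear subspace such that the scheme $Z := X \cap \Pi$ is finite and non-empty. Then $Z$ is $(e-c+1)$-regular.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By Theorem~\ref{thm-equations}, some element of $\fa_{e-c+1}$ does not vanish identically on the line. Its zero scheme on the line has length $e-c+1$ and contains the intersection with $X$.

(ii) Let $I(Z)$ be the saturated ideal of $Z$, and set $R := P/I(Z)$. This is a Cohen--Macaulay ring of dimension one. Choose a linear form $h$ that vanishes at no point of $Z$. Then $h$ is $R$-regular, and $\Lambda := \Pi \cap V(h)$ is disjoint from $X$. The ring $R/hR$ is a quotient of $P/(\fa+I(\Lambda))$. By Corollary~\ref{cor-restriction}, it vanishes in degree $e-c+1$. Hence $\reg R = \reg R/hR \leqslant e-c$, that is, $\reg I(Z) \leqslant e-c+1$.
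\end{proof}

\end{document}
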